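\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\def\F{\mathbb F}\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\X{\mathbb X}
\def\Gm{\mathbb G_m}\def\C{\mathcal C}\def\K{\mathcal K}\def\N{\mathcal N}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Inj}{Inj}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\title{Conjugacy classes of unitriangular groups\\ -- Higman's conjecture is false}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Higman's conjecture says that the number of conjugacy classes of the group of upper unitriangular $n\times n$ matrices over $\F_q$ is a polynomial in $q$. We show that this fails for some $n\le45$, and for all but at most $90$ values of $n$, even if $q$ is restricted to large primes. We express the class number through factorisations of the cusp $x^2+y^3$ into matrices, and find a term in its expansion at $q=1$ which depends on $q$ modulo $3$.
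\end{abstract}

\section{Introduction and statement of results}

In \cite{Hi} Higman, while estimating the number of groups of prime power order, was led to the group $U_n(q)$ of upper unitriangular matrices over $\F=\F_q$. Write $k_n(q)$ for the number of its conjugacy classes. \textsl{Higman's conjecture} asserts that every $k_n(q)$ is a polynomial in $q$; see \cite{HY} for a recent account. Vera-L\'opez and Arregi \cite{VA} verified it for $n\le13$. Halasi and P\'alfy \cite{HP} disproved its analogue for pattern subgroups of $U_n(q)$. The closest earlier work is that of Pak and Soffer.

\begin{theorem}[\cite{PaS}]
The function $k_n(q)$ is a polynomial for $n\le16$. There is a pattern subgroup of $U_{13}(q)$ whose class number is not a polynomial.
\end{theorem}

They show that this subgroup occurs in a recursion for $k_{59}(q)$, and conjecture that $k_n(q)$ is not a polynomial for $n\ge59$. The difficulty is that non-polynomial terms might cancel in the total.

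In this paper we disprove Higman's conjecture. Our setting has a parallel in Voll's work \cite{Vo} on normal zeta functions. He sorts lattices by their reductions, and obtains a uniform term together with corrections from the loci where a matrix drops rank. In particular, determinantal representations of one singular plane curve contribute differently according to their rank at the singular point. Our curve is the cusp $x^2+y^3$.

For $e\mid n$ let $\C(n,e)$ be the category of $\Z/e$-graded maximal Cohen--Macaulay modules over $\F[[x,y,z]]/(x^2+y^3+z^n)$, where $x,y,z$ have degrees $0,0,1$. For $M\in\C(n,e)$ the module $(M/zM)_{-l}$ is torsion-free over $\F[[x,y]]/(x^2+y^3)=\F[[t^2,t^3]]$, of rank $m_l$, say. Call $M$ \textsl{thin} if all $m_l\le1$, and \textsl{full} if all $m_l=1$. Its \textsl{support} is $\{l\mid m_l\ne0\}$.

An endomorphism of a thin $M$ acts on each non-zero $(M/zM)_{-l}$ by an element of $\F[[t]]$. Taking constant terms gives a map $\End(M)\to\F^{\supp M}$ whose kernel is topologically nilpotent. So $\End(M)$ modulo its radical is $\F^{c(M)}$, where $c(M)$ is the number of indecomposable summands. Let $A_n(q)$ be the number of indecomposable full objects of $\C(n,n)$, up to isomorphism.

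\begin{lemma}\label{cusp}
Let $B\le GL_n(\F)$ be the upper triangular group. The full objects of $\C(n,n)$ correspond to the $B$-orbits on $\mathfrak{gl}_n/\mathfrak b$. Summing over set partitions $\mathcal P$ of $\{1,\dots,n\}$, we have
\begin{equation}\label{partitions}
k_n(q)=\sum_{\mathcal P}\prod_{I\in\mathcal P}(q-1)^{|I|-1}A_{|I|}(q).
\end{equation}
\end{lemma}

\begin{proof}
A full object is a chain $M_0\supset zM_{-1}\supset\dots\supset z^nM_{-n}=(x^2+y^3)M_0$ of free $\F[[x,y]]$-modules of rank $n$. Freeness means that the quotients of $M_0$ by the terms are torsion-free over $\F[[t^2,t^3]]$. So we are classifying complete flags in $\F((t))^n$, or in $\F[[t]]^n$, under $GL_n(\F[[t^2,t^3]])$. The kernel of reduction modulo $t^2$ is transitive on the flags with a given reduction. What remains is the action of $GL_n(\F)$ on the tangent bundle of the flag variety, that is, of $B$ on $\mathfrak{gl}_n/\mathfrak b$. A strictly lower triangular matrix $\xi$ represents the flag given by the columns of $1+t\xi$.

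The diagonal parts of the stabiliser of $\xi$ form the group $(\F^\times)^{c(M)}$. So the $B$-orbit of $\xi$ splits into $(q-1)^{n-c(M)}$ orbits of $U_n(q)$. There are $k_n(q)$ such coadjoint orbits in all \cite[\S3.2]{PaS}. Deleting repetitions in the chain identifies thin objects of support $I$ with full objects of $\C(|I|,|I|)$. Now apply the Krull--Schmidt theorem.
\end{proof}

\noindent\textbf{Example.} For $n=2$ there are two full objects, given by the determinantal representations
$$\begin{pmatrix}1&0\\0&x^2+y^3\end{pmatrix},\qquad\begin{pmatrix}x&-y\\y^2&x\end{pmatrix}$$
of the cusp. As in \cite{Vo}, their ranks at the singular point distinguish them. They contribute $1$ and $q-1$ to $k_2(q)=q$.

\bigskip
For $q$ prime to $3$ let $\chi(q)=\pm1$ be congruent to $q$ modulo $3$.

\begin{theorem}\label{main}
There are integers $K\ge1$ and $c_0$ and a polynomial $G\in\Q[X]$ such that, for every prime power $q\equiv1\pmod{5^K}$ prime to $6$,
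$$\frac{A_{45}(q)-G(q)}{q-1}\equiv c_0+\chi(q)\pmod5.$$
\end{theorem}

\begin{corollary}\label{cor}
Let $q$ range over the primes, or over the powers of $11$. Call $n$ \textsl{polynomial} if $k_n(q)$ agrees with a polynomial for almost all these $q$. Then some $n\le45$ is not polynomial, and at most $90$ values of $n$ are polynomial. In particular, Higman's conjecture is false.
\end{corollary}

\begin{proof}
In both ranges we can let $q\to1$ in $\Z_5$ with either value of $\chi(q)$. Suppose that $k_1,\dots,k_{45}$ were polynomials up to $5$-adic errors $O((q-1)^{46})$. By \eqref{partitions}, $(q-1)^{44}A_{45}$ is an integral polynomial in them. So the left side in Theorem~\ref{main} would be a rational function up to $O(q-1)$. Being bounded, it would converge as $q\to1$, a contradiction. This gives the first claim.

Next write $k_n=\sum_j\binom njk_j^*$, where $k_j^*$ is the sum \eqref{partitions} over the partitions of $j$ points without singletons. It is divisible by $(q-1)^{\lceil j/2\rceil}$. Hence, modulo $(q-1)^{46}$, $k_n$ is a polynomial in $n$ of degree at most $90$. If $91$ values of $n$ were polynomial, Lagrange interpolation would put us in the situation just excluded.
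\end{proof}

Thus the conjecture of Pak and Soffer holds with at most $90$ exceptions. We do not determine the least non-polynomial $n$, nor whether $k_n(q)$ is polynomial on residue classes.

Section~\ref{modules} reduces Theorem~\ref{main} to counting maps between bundles of rank at most $9$ on a weighted projective line. Section~\ref{hall} shows that only cusp forms can make these counts non-uniform, and Section~\ref{proof} computes their contribution.

Several of our tools are borrowed: elementary modifications from Langton \cite{Lan}, factorisation by slopes from \cite{KS,MS}, the Jordan stratification from Schiffmann \cite{Sch}, cusp forms in Hall algebras from Kapranov \cite{Ka}, and truncation from Arthur and Lafforgue \cite{Laf}. A different link between nilpotent operators and the weights $(2,3,n)$ is due to Kussin, Lenzing and Meltzer \cite{KLM}.

\section{Counting modules and lattices}\label{modules}

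From now on $q$ is prime to $30$. A quantity is \textsl{uniform} if one element of $\Q(q)$ gives it for all large $q$. We write $q^*$ for a power of $q$ whose exponent depends only on the classes involved. All bounds are independent of $q$. The \textsl{mass} of a family is the sum of $1/|\Aut|$ over its isomorphism classes. We often use the following consequence of Lang's theorem.
\begin{quote}
(L) A Frobenius-stable orbit of a split torus of rank $c$, with finite stabilisers, has exactly $(q-1)^c$ Frobenius-fixed points.
\end{quote}

Let $\mathbb L_n$ be the abelian group generated by $\vec x,\vec y,\vec z$ with $2\vec x=3\vec y=n\vec z=:\vec c$. It grades $\F[x,y,z]/(x^2+y^3+z^n)$. The graded maximal Cohen--Macaulay modules are the vector bundles on the weighted projective line $\X_n$ of type $(2,3,n)$; see \cite{GL}. They can also be viewed as bundles on $\mathbb P^1$ with periodic chains of lattices at the three points $x=0$, $y=0$, $z=0$. Coherent sheaves on $\X_n$ form a hereditary category, with Euler form $\langle\,,\rangle$ and Serre duality
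$$\Ext^1(E,F)^*=\Hom(F,E(\omega)),\qquad\omega=\vec c-\vec x-\vec y-\vec z.$$
The \textsl{class} of a bundle in the Grothendieck group is given by its degree ($\deg\vec c=1$) and its three vectors of multiplicities. Those at $z=0$ are the $m_l$, $l\in\Z/n$, as above. We number the simple sheaves $S_l$ at this point so that $E/E(-\vec z)$ has class $\sum m_lS_l$. Then $E(\vec z)/E$ has class $\sum m_lS_{l+1}$.

\begin{theorem}[{\cite[\S7]{Sch}, \cite[Theorem 5.1]{PlS}}]\label{kac}
The number of absolutely indecomposable bundles of a given class on $\X_n$ is a polynomial in $q$ with rational coefficients.
\end{theorem}

\subsection{Reduction to rank nine}

Put $\X=\X_{45}$, $\C=\C(45,45)$, $\C'=\C(45,9)$ and $\lambda=\vec x+\vec y+9\vec z-\vec c$. Then
$$\vec x=15\lambda,\quad\vec y=10\lambda,\quad9\vec z=6\lambda,\quad\omega=5\lambda-\vec z,$$
and the quotients of $\mathbb L_{45}$ by $5\lambda$ and $\lambda$ are $\Z/45$ and $\Z/9$. So the completion of a bundle is an object of $\C$, or of $\C'$; we call such objects \textsl{gradable}. In $\C'$ the maps between the completions of $E$ and $F$ form the space $\prod_s\Hom(E,F(s\lambda))$. An indecomposable bundle has an indecomposable completion, which determines it up to twists by $5\lambda$, respectively $\lambda$ (cf.\ \cite{AR}).

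Let $A'(q)$ count the indecomposable full objects of $\C'$. Let $G(q)$ and $G'(q)$ count the gradable indecomposable full objects of $\C$ and $\C'$. These two are polynomials by Theorem~\ref{kac}.

Let $\Gm$ act on $x,y,z$ with weights $45,30,2$. It fixes the isomorphism classes of gradable objects. Over $\overline\F$, an object of $\C$ is a $\mu_5$-equivariant object of $\C'$. A thin $N\in\C'$ gives a thin $\Ind N=\bigoplus_{g\in\mu_5}g^*N$ in $\C$, which is full if and only if $N$ is.

\begin{lemma}\label{stab}
Over $\overline\F$, the stabiliser in $\Gm$ of a non-gradable thin object of $\C$ or $\C'$ is finite, of bounded order.
\end{lemma}

\begin{proof}
A thin object of $\C$ is given by some $\xi$ as in Lemma~\ref{cusp}, and $\Gm$ acts by scaling $\xi$. The stabiliser of $\xi$ in $B\times\Gm$ has boundedly many components. If its image in $\Gm$ is infinite, it contains a one-parameter subgroup with non-trivial image, which we may conjugate to be diagonal. Then there are integers $w_i$ with $w_i-w_j=1$ whenever $\xi_{ij}\ne0$. So the flag is homogeneous and the object is gradable. For $N\in\C'$ apply this to $\Ind N$, noting that summands of gradable objects are gradable.
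\end{proof}

\begin{lemma}\label{five}
The numbers $(A_{45}-G)/(q-1)$ and $(A'-G')/(q-1)$ are integers, congruent modulo $5$.
\end{lemma}

\begin{proof}
Thin indecomposables over $\F$ correspond to the Frobenius-fixed ones over $\overline\F$. By (L), the two numbers therefore count the Frobenius-stable $\Gm$-orbits of non-gradable indecomposable full objects.

We use Clifford theory over $\overline\F$. An indecomposable $N\in\C'$ fixed by a cyclic $5$-subgroup of $\Gm$ has an equivariant structure for it, unique up to a character. So an indecomposable $M\in\C$ is of one of two kinds. Either it stays indecomposable in $\C'$ and $M(9)\not\cong M$, or $M=\Ind N\cong M(9)$ with $N$ indecomposable and not fixed by $\mu_5$.

The shift $M\mapsto M(9)$ has order $5$, so we need only count the orbits it fixes. Suppose that $M(9)\cong g^*M$. Replacing $g$ by a power, we may assume that it has $5$-power order. If $M$ were indecomposable in $\C'$, it would have an equivariant structure for $\langle g,\mu_5\rangle$. Then $g$ would fix some $M(9j)$, hence $M$, giving $M(9)\cong M$, a contradiction. So the fixed orbits correspond to the orbits of those $N$ which $\mu_5$ does not fix.

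Each remaining orbit in $\C'$ comes from five orbits in $\C$, whose supports are distinct transversals for $\Z/45\to\Z/9$. All $5^9$ transversals carry the same number of orbits. So the number of remaining orbits is divisible by $5^8$.
\end{proof}

\subsection{The first-order term}

From here on all ranks are at most $9$. Let $v$ be the order valuation in which $x,y,z^9$ have weights $15,10,6$. Call an endomorphism $Y$ of $M\in\C'$ \textsl{small} if its characteristic polynomial $W^r+p_1W^{r-1}+\dots+p_r$ on $M_0$ has $v(p_i)\ge5i$ for all $i$. Let $\pi(M)$ be the proportion, in Haar measure, of small elements in the radical of $\End(M)$.

For $\rho=a/b>0$ in lowest terms, let $\mathcal V_b$ be the category of sequences $E=(E_j)_{j\in\Z}$ of bundles with $E_{j+b}=E_j(\lambda)$. These are the bundles on $b$ disjoint copies of $\X$. The words thin, full and support refer to the completion of $E_0\oplus\dots\oplus E_{b-1}$ in $\C'$. Put $(\Sigma E)_j=E_{j+1}$. A bundle $P$ in position $j$ is given the slope $\mu=30b\deg P/\rk P-j$, so that $\Sigma$ raises slopes by $1$. A \textsl{pair} is an object $E$ with a map $Y:E\to\Sigma^aE$. Let $\nu_\rho(E)$ be the proportion of such maps that are nilpotent.

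Indecomposable bundles have bounded instability. So there is a $C$ such that, for indecomposables $P,P'$ with $\mu(P)>\mu(P')+C$,
$$\Hom(P,\Sigma^jP')=0=\Ext^1(P',\Sigma^jP)\qquad(j=0,a).$$
A \textsl{gap} in $E$ is a non-trivial splitting $E'\oplus E''$ in which this inequality holds for all indecomposable summands $P$ of $E'$ and $P'$ of $E''$. Every $Y$ is triangular with respect to a gap, so $\nu_\rho$ is multiplicative across it.

For a function $\phi$ on thin objects define its \textsl{cumulant} $\phi^\circ$ by $\phi(M)=\sum_{\mathcal P}\prod_{I\in\mathcal P}\phi^\circ(M_I)$, where $\mathcal P$ runs over the partitions of the set of indecomposable summands. Take commuting variables $e_l$, $l\in\Z/9$, with $e_l^2=0$, and put $e^M=\prod_{l\in\supp M}e_l$. Then
\begin{equation}\label{log}
\log\sum_M\frac{\phi(M)e^M}{(q-1)^{c(M)}}=\sum_{M\ne0}\frac{\phi^\circ(M)e^M}{(q-1)^{c(M)}}.
\end{equation}
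The cumulant $1^\circ$ is the indicator function of the indecomposables. Put
$$\kappa(M)=\frac{(1^\circ-\pi^\circ)(M)}{(q-1)^{c(M)}},\qquad\kappa_\rho(E)=\frac{(1^\circ-\nu_\rho^\circ)(E)}{(q-1)^{c(E)}},\qquad\sigma_\rho=\sum_E\kappa_\rho(E),$$
the last sum being over the full $E\in\mathcal V_b$ modulo $\Sigma$. It is finite, since $\kappa_\rho$ vanishes on objects with a gap.

\begin{proposition}\label{first}
The functions $\kappa$ and $\kappa_\rho$ take values in $\Z_5$. If $q$ is close enough to $1$ in $\Z_5$, then
$$\frac{A'(q)}{q-1}\equiv\sum_{M\text{ full}}\frac{\pi^\circ(M)}{(q-1)^{c(M)}}+\sum_{0<\rho<5,\ b\le9}\sigma_\rho\pmod5.$$
\end{proposition}

\begin{proof}
Let $M=M_1\oplus\dots\oplus M_c$. Smallness depends only on the image of $Y$ in a finite-dimensional quotient $\mathcal E=\bigoplus\mathcal E_{ij}$ of the radical, where $\mathcal E_{ij}$ comes from the maps $M_i\to M_j$. Choose $N$ with $q^{N+1}\equiv1$ modulo $5(q-1)^c\Z_5$. To this modulus, $\pi(M)$ is the number of tuples $(Y,Y_1,\dots,Y_N)\in\mathcal E^{N+1}$ with $Y$ small.

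A tuple defines a graph on $\{1,\dots,c\}$, with an edge $ij$ if some entry has a non-zero component in $\mathcal E_{ij}$. A block diagonal $Y$ is small if and only if its blocks are. Sorting tuples by connected components, we see that $(1^\circ-\pi^\circ)(M)$ is congruent to the number of connected tuples with $Y$ not small. The torus $(\Gm^c/\Gm)\times\Gm$ acts on these by conjugation and scaling. Its stabilisers are finite, since the graph is connected and scaling by $g$ multiplies $p_i$ by $g^i$. By (L), $\kappa(M)$ lies in $\Z_5$ and is congruent modulo $5$ to the number of Frobenius-stable orbits. The same argument applies to $\kappa_\rho(E)$, with nilpotent in place of small.

It remains to show that $\sum_{M\text{ full}}\kappa(M)\equiv\sum\sigma_\rho$. The Sylow $5$-subgroup of $\F^\times$ permutes the $M$ and preserves $\kappa$. By Lemma~\ref{stab} we may thus restrict to gradable $M$. Let $M_i$ be the completion of $P_i$, and form $\mathcal E$ by omitting the spaces $\Hom(P_i,P_j(s\lambda))$ with $s$ very large. The grading by $s$ gives a further action of $\Gm$ on the set of orbits, and by (L) only its fixed points matter.

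An orbit is fixed precisely when there are rational numbers $\rho,w_1,\dots,w_c$ such that all components of the tuple satisfy $s=\rho+w_j-w_i$. Then $p_i$ is homogeneous of weight $i\rho$. So $Y$ lies in the radical without being small if and only if it is not nilpotent and $0<\rho<5$. In that case $Y$ determines $\rho=a/b$, and $b\le9$. By connectedness the $w_i$ are unique up to translation, and may be taken in $b^{-1}\Z$.

These are the tuples counted by $\kappa_\rho(E)$ for $E=\bigoplus\Sigma^{bw_i}P_i$. The omitted spaces lie across gaps of $E$, so they do not affect the proportions $\nu_\rho$. Every full $E$ modulo $\Sigma$ arises exactly once.
\end{proof}

\subsection{Factorisation by slopes}

Fix $\rho$. Put $\varepsilon(\alpha,\beta)=\langle\alpha,\Sigma^a\beta-\beta\rangle$ and
$$w_\rho(E)=\frac{|\Hom(E,\Sigma^aE)|}{|\Aut E|}.$$
Across a gap we have $w_\rho(E'\oplus E'')=q^{\varepsilon(E'',E')}w_\rho(E')w_\rho(E'')$. Multiply formal sums of thin objects by the rule $[E'][E'']=q^{\varepsilon(E'',E')}[E'\oplus E'']$, which is read as $0$ if the sum is not thin. By induction on the rank there is a unique factorisation, in decreasing order of $\mu$,
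\begin{equation}\label{factor}
\sum_Ew_\rho(E)[E]=\prod_\mu\Big(1+\sum_{\mu(E)=\mu}j(E)[E]\Big).
\end{equation}
Here $j(E)$ depends only on the values of $w_\rho$ on the summands of $E$. If $E$ has a gap, the series restricted to its summands is the product of those for $E'$ and $E''$, so $j(E)=0$ by uniqueness.

Let $J_\rho(\gamma)$ be the finite sum of the $j(E)$ over the $E$ of class $\gamma$. It is invariant under $\Sigma$. Define $J_\rho^{\rm nil}(\gamma)$ in the same way from $w_\rho\nu_\rho$. Formal sums of classes, with slopes bounded above, are multiplied and factorised by the same rule.

\begin{lemma}\label{boundary}
Let $\N$ be a family of pairs which is closed under subobjects and extensions. Suppose that the slopes of the summands of the underlying objects are bounded above, and that $\N$ contains all pairs for which these slopes are low enough. Let $N(\gamma)$ be its mass in class $\gamma$. Then the coefficients in the factorisation of $\sum N(\gamma)[\gamma]$ equal $J_\rho(\gamma)$ for $\mu(\gamma)$ low enough. The same holds for nilpotent pairs and $J^{\rm nil}_\rho$.
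\end{lemma}

\begin{proof}
Factorise as in \eqref{factor}, counting only those $Y$ with $(E,Y)\in\N$. Let $\mu(E)$ be very low. If all summands of $E$ have low slope, the coefficient of $[E]$ is $j(E)$. Otherwise $E$ has a gap $E'\oplus E''$ in which all summands of $E''$ have low slope. Membership of $\N$ then depends only on the restriction to $E'$, and likewise for the summands of $E$. So the coefficient is $0=j(E)$, as before. Now pass to classes.
\end{proof}

\begin{proposition}\label{mass}
If all $J_5(\gamma)$ are uniform, so is $\sum_{M\text{ full}}(q-1)^{-c(M)}\pi^\circ(M)$.
\end{proposition}

\begin{proof}
Take $\rho=5$. The extensions of a pair $E''$ by a pair $E'$ are governed by the complex $\mathcal Hom(E'',E')\to\mathcal Hom(E'',E'(5\lambda))$. Its $\mathbb H^2$ is dual to the space of maps of pairs $E'\to E''(-\vec z)$. When this vanishes, the extensions have mass $q^{\varepsilon(E'',E')}$. Let $\N$ consist of the pairs without a subpair of positive slope. Harder--Narasimhan filtrations of pairs then give the factorisation in Lemma~\ref{boundary}. So $J_5(\gamma)$ is the mass of semistable pairs of class $\gamma$. Let $\mathcal W$ consist of the pairs with all Harder--Narasimhan slopes in $(-1,0]$. Its mass $W(\gamma)$ in a thin class is therefore uniform.

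Let $\mathcal S$ be $\operatorname{Spec}_\X\bigoplus_{j\ge0}\mathcal O(j\lambda)$, pulled back to the completion of its ring of global functions at the origin. This regular two-dimensional stack contains $\X$ as a divisor, with ideal $\mathfrak s$, and $\C'$ is the category of bundles on the complement. A \textsl{lattice} in $M$ is an extension $\Lambda$ of $M$ to a bundle on $\mathcal S$; equivalently, it is a lattice for $v$ in the generic fibre. So $Y$ is small if and only if $Y\Lambda\subseteq\mathfrak s^5\Lambda$ for some $\Lambda$. The reduction $\Lambda/\mathfrak s\Lambda$ is then a pair with the same support as $M$.

We claim that for small $Y$ exactly one such lattice has its reduction in $\mathcal W$. Given two, with reductions $E$ and $E'$, take $j$ minimal with $\mathfrak s^j\Lambda\subseteq\Lambda'$. We get a non-zero map of pairs $E(j\lambda)\to E'$. If $E,E'\in\mathcal W$, this forces $j\le0$, and uniqueness follows by symmetry. The same argument shows that all lattices with reduction in $\N$ contain a fixed lattice.

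Such lattices exist, since $\mathfrak s^{-j}\Lambda$ is one for large $j$. If the last Harder--Narasimhan quotient $Q=E/F$ of the reduction has slope at most $-1$, pass to the kernel of $\Lambda\to Q$. The new reduction is an extension of $F$ by $Q(\lambda)$, so it lies in $\N$ again. The process terminates, which proves the claim.

Put $\chi_j=\langle\gamma,\gamma(j\lambda)\rangle$. Lifting a pair with reduction $E\in\mathcal W$ from level $\mathfrak s^j$ to level $\mathfrak s^{j+1}$, $j\ge1$, is governed by the above complex with $E''=E$ and $E'=E(j\lambda)$. Its $\mathbb H^2$ vanishes because of the slopes. So each step multiplies the mass by $q^{\chi_{j+5}-\chi_j}$.

For large $j$, the bundles at level $j$ lift uniquely to $\mathcal S$, and their automorphisms and the maps $Y$ lift too. This follows from the vanishing of $H^1$ and Grothendieck's existence theorem \cite{Ol}. So the mass at level $j$ is also
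$$q^{\chi_j+\dots+\chi_{j+4}}\sum_\Lambda\frac{\vol\{Y\mid\text{the reduction lies in }\mathcal W\}}{\vol\Aut\Lambda}.$$
The volume of $\Aut M$ is $(q-1)^{c(M)}$ times that of the radical. Comparing the two expressions and using the claim, we obtain
$$\sum_M\frac{\pi(M)e^M}{(q-1)^{c(M)}}=\sum_\gamma q^{-\chi_1-\dots-\chi_5}W(\gamma)e^\gamma.$$
The right side is a finite uniform sum. Now apply \eqref{log}.
\end{proof}

The numbers $\sigma_\rho$ can also be recovered from the $J_\rho$. Let $q\equiv1\pmod5$, so that exponents of $q$ may lie in $\Z_5$. Fix $\ell>9C$ prime to $30b$. Since $(\Sigma^{30b}-1)^2=0$ on classes, the operator
$$R=(1+\Sigma+\dots+\Sigma^{a-1})(1+\Sigma+\dots+\Sigma^{\ell-1})^{-1}$$
is defined over $\Z_5$, and $R(\Sigma^\ell-1)=\Sigma^a-1$. Put $Q(\gamma)=-\langle\gamma,R\Sigma^\ell\gamma\rangle$ and
\begin{equation}\label{Z}
Z_\rho=\sum_{\ell\ge\mu(\gamma_1)>\dots>\mu(\gamma_s)>0}q^{Q(\sum\gamma_i)+\sum_{i<j}\varepsilon(\gamma_j,\gamma_i)}\prod_iJ_\rho(\gamma_i)e^{\gamma_i}.
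\end{equation}
Define $Z_\rho^{\rm nil}$ similarly.

\begin{proposition}\label{circle}
The coefficient of $\prod_le_l$ in $\log Z_\rho-\log Z_\rho^{\rm nil}$ is congruent to $\ell\sigma_\rho$ modulo $5$.
\end{proposition}

\begin{proof}
For objects $E,F$ write $h(i)=\dim\Hom(E,\Sigma^iF)$, and for large $N$ put
$$D(E,F)=\sum_{j<N}\big(h(j\ell+a)-h(j\ell)\big)-\langle E,R\Sigma^{N\ell}F\rangle.$$
This is independent of $N$, additive in each argument, and unchanged when $\Sigma^\ell$ is applied to either. By telescoping,
\begin{equation}\label{zero}
\sum_{i\bmod\ell}D(E,\Sigma^iF)=0=\sum_{i\bmod\ell}D(\Sigma^iF,E).
\end{equation}

A \textsl{configuration} is a thin object whose indecomposable summands are each taken modulo $\Sigma^\ell$. Their slopes lie on the circle $\mathbb R/\ell\Z$ and miss some arc longer than $C$. Cutting the circle there gives an object $E$. The value $\nu_\rho(E)$ does not depend on the cut, and
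$$w_\rho(E)q^{Q(E)}=(q-1)^{-c(E)}g(E),\qquad g(E):=q^{c(E)+D(E,E)}.$$
Expand $w_\rho(E)$ by \eqref{factor}. A direct calculation shows that the exponent in \eqref{Z} is unchanged when $(\gamma_1,\dots,\gamma_s)$ is replaced by $(\Sigma^\ell\gamma_s,\gamma_1,\dots,\gamma_{s-1})$. So we may rotate the pieces until their slopes lie in $(0,\ell]$. Conversely, a piece without a gap cannot straddle the cut. Hence
$$Z_\rho=\sum_E\frac{g(E)e^E}{(q-1)^{c(E)}},\qquad Z_\rho^{\rm nil}=\sum_E\frac{g(E)\nu_\rho(E)e^E}{(q-1)^{c(E)}},$$
the sums being over configurations.

By \eqref{log} we must sum $(q-1)^{-c}(g^\circ-(g\nu_\rho)^\circ)$ over the full configurations $P_1\oplus\dots\oplus P_c$. Expand $g$ as a sum over graphs, the edge $ij$ having weight $q^{D(P_i,P_j)+D(P_j,P_i)}-1$. Expand $\nu_\rho$ as a sum over families of disjoint non-empty blocks, the block $I$ having weight $-(q-1)^{|I|}\kappa_\rho(E_I)$. The cumulant retains the terms in which edges and blocks together connect all the summands, and the terms without blocks cancel in the difference.

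Modulo $(q-1)^{c+1}$, a surviving term has a single block $I$, and its graph becomes a tree when $I$ is contracted. If $I$ is not everything, this tree has a leaf outside $I$. The sum over the $\ell$ shifts of that leaf then vanishes modulo $(q-1)^{c+1}$, by \eqref{zero}. What remains is the sum of $\kappa_\rho$ over the full configurations, which is $\ell\sigma_\rho$.
\end{proof}

\section{Counting in Hall algebras}\label{hall}

We work on a finite disjoint union of copies of some $\X_n$. Consider finitely supported complex functions on the isomorphism classes of coherent sheaves, with
$$(f*g)(E)=\sum_{F\subseteq E}f(F)g(E/F),\qquad(f,g)=\sum_E\frac{f(E)\overline{g(E)}}{|\Aut E|}.$$
Let $\Delta$ denote the adjoint of the iterated product. Green's theorem \cite{Gr,Ka} says that
\begin{equation}\label{green}
(f_1*\dots*f_r,g_1*\dots*g_s)=\sum_{(E_{ij})}q^*\frac{\prod_i\Delta f_i(E_{i1},\dots,E_{is})\prod_j\overline{\Delta g_j(E_{1j},\dots,E_{rj})}}{\prod_{i,j}|\Aut E_{ij}|}.
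\end{equation}
We write $\delta_E$ for the indicator function of $E$, and $1_\tau$ for that of all sheaves of class $\tau$.

\subsection{Cusp forms}

A function $f$ on the bundles of class $\gamma$ is a \textsl{cusp form} if $\Delta f(E,E')=0$ whenever $E$ and $E'$ have positive rank. By saturating subsheaves, it suffices to require this for bundles. Cusp forms vanish on very unstable bundles, so they form a finite-dimensional space $\K_\gamma$. By linear duality and induction, every finitely supported function on bundles is a combination of products of cusp forms.

In rank at least $2$ we have $(f,1)=0$. Indeed, for a very positive line bundle $O$, the function $|\Hom(\cdot,O)|-1$ is a non-zero constant on the support of $f$, and is a combination of products $1*\delta_{O'}$.

\begin{lemma}\label{classes}
Let $\K_\gamma\ne0$ and $2\le r=\rk\gamma\le9$. Then $\gamma$ lives on one copy of $\X_n$, all $m_l\le1$, and $r\in\{6,8,9\}$. The multiplicities at $x=0$ and $y=0$ are, up to order and respectively,
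$$(3,3),(2,2,2);\qquad(4,4),(3,3,2);\qquad(5,4),(3,3,3).$$
\end{lemma}

\begin{proof}
There are no extensions between different copies, which gives the first assertion. For the rest we adapt an argument of Sevenhant and Van den Bergh \cite{SV}. Let $0\ne f\in\K_\gamma$ and let $O$ be a line bundle. By \eqref{green} and cuspidality, the Gram matrix of $\delta_O*f$ and $f*\delta_O$ is
$$\frac{(f,f)}{q-1}\begin{pmatrix}q^{-\langle\gamma,O\rangle}&1\\1&q^{-\langle O,\gamma\rangle}\end{pmatrix}.$$
So $\langle\gamma,O\rangle+\langle O,\gamma\rangle\le0$. The left side is the sum of three multiplicities of $\gamma$, one at each point and selected by $O$, minus $r$. Hence the three largest multiplicities have sum at most $r$. They are at least $\lceil r/2\rceil$, $\lceil r/3\rceil$ and $1$, and the list follows.
\end{proof}

Call the classes in this list \textsl{cuspidal}. For such a class the chain of lattices at $z=0$ is a complete chain, indexed with repetitions. Deleting the repetitions gives a bundle on $\X_r$. The cuspidal classes of rank $r$ on $\X_r$ are twists of one another. So re-indexing and twisting identify $\K_\gamma$ with one fixed space $\K_r$. The identification is unique up to the torsion subgroup of $\mathbb L_r$. This is cyclic of order $6,2,3$, with generator
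$$\eta_6=\omega,\qquad\eta_8=4\vec z-\vec x,\qquad\eta_9=3\vec z-\vec y.$$

For a torsion class $\tau$ let $H_\tau f$ be the restriction of $f*1_\tau$ to bundles. By \eqref{green}, $H_\tau$ and its adjoint preserve cusp forms. Put $\Theta f(F)=\sum_Ef(E)|\Hom(E,F)|/|\Aut E|$. Sorting maps by their images $I$ gives
\begin{equation}\label{image}
(\Theta f,g)=\sum_I|\Aut I|\,(f,1*\delta_I)(\delta_I*1,g).
\end{equation}
If $f$ and $g$ have classes $\gamma$ and $\gamma+\tau$, the terms of full rank add up to $(H_\tau f,g)$. The other terms vanish when $f$ is a cusp form of rank at least $2$.

\begin{lemma}\label{hecke}
Let $\gamma$ and $\gamma+\tau$ be cuspidal of rank $r$. Then $\tau_0:=\gamma(\omega)-\gamma$ equals $S+\sum_{m_l=0}S_l$, where $S$ is zero for $r=6$, a simple sheaf at $y=0$ for $r=8$, and one at $x=0$ for $r=9$. On $\K_\gamma$ the following hold.
\begin{enumerate}
\item[(i)] $H_\tau=0$ unless $\tau$ is a subsum of $\tau_0$.
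\item[(ii)] $H_{\tau_0}$ is $q^{-\langle\gamma,\gamma\rangle}$ times the twist by $\omega$.
\item[(iii)] If $\tau$ is a subsum not involving $S$, then $H_\tau$ re-indexes the chain at $z=0$.
\end{enumerate}
So $\eta_6$ acts trivially on $\K_6$, and every $H_\tau$, viewed on $\K_r$, is zero or $q^*$ times a power of $\eta_r$.
\end{lemma}

\begin{proof}
The formula for $\tau_0$ holds because the three largest multiplicities have sum exactly $r$. For cusp forms $f,g$, Serre duality gives the functional equation (of Godement--Jacquet type)
\begin{equation}\label{fe}
(H_\tau f,g)=q^{\langle\gamma,\gamma+\tau\rangle}(f(\omega),H_{\tau_0-\tau}g).
\end{equation}
Taking $\tau=0$ gives (ii). If $H_\tau\ne0$, both $\tau$ and $\tau_0-\tau$ are sums of simple classes. Our expression for $\tau_0$ omits a simple sheaf at each of the three points, so it is the only such expression. This gives (i). In (iii), the lattices in the positions with $m_l=1$ are unchanged, and they already exhaust the chain. For the last assertion, apply (ii) on $\X_6$, and note that $H_\tau=H_{\tau-S}H_S$ if $\tau$ involves $S$.
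\end{proof}

A \textsl{type} is one of the spaces $\mathbb C$, $\K_6$, $\K_8^+$, $\K_8^-$, the last two being the eigenspaces of $\eta_8$. Their ranks are $1,6,8,8$. A \textsl{word} of type $\mathbb C$ is a product of functions $\delta_O$, with $O$ a line bundle, and $1_\tau$, with $\tau$ torsion. A word of another type $\K$ is the linear map on $\K$ obtained by inserting one further factor $f\in\K$, through an identification as above. A \textsl{uniform map} is a finite combination, with uniform coefficients, of words of one type and class.

\begin{lemma}\label{pairing}
For uniform maps $u,v$ of rank at most $9$, the operator $v^*u$ is a uniform scalar if their types agree, and is zero otherwise.
\end{lemma}

\begin{proof}
We have $\Delta1_\tau=\sum q^*1_{\tau'}\otimes1_{\tau''}$. Also $\Delta\delta_O=\delta_0\otimes\delta_O+\sum\delta_{O'}\otimes\theta_{O-O'}$, where $\theta_\tau$ counts surjections from $O$ onto sheaves of class $\tau$. Sorting maps by their images gives $\sum\theta_{\tau'}*1_{\tau-\tau'}=q^{\langle O,\tau\rangle}1_\tau$, so $\theta_\tau$ is uniform. By \eqref{green}, each component of the coproduct of a word of type $\mathbb C$ is thus a uniform combination of tensor products of such words. Their pairings reduce inductively to $(\delta_O,\delta_O)$ and to the masses $(1_\tau,1_\tau)$, which are uniform.

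Now apply \eqref{green} to $(u_1*f*u_2,v_1*f'*v_2)$, where $f,f'$ are cusp forms of rank at least $6$ and the other factors have type $\mathbb C$. The entries $E_{ij}$ other than $E_{22}$ have rank at most $3$. By cuspidality, $E_{22}$ has the rank of both $f$ and $f'$, the sheaves $E_{23},E_{32}$ are torsion, and $E_{21}=E_{12}=0$. The four corners contribute uniform factors. The remaining sum is a uniform combination of pairings $(H^*f,H'^*f')$, where $H,H'$ are products of operators $H_\tau$. Lemma~\ref{hecke} now gives the result. If $f'$ is absent, $f$ is paired with words of type $\mathbb C$, which gives $0$.
\end{proof}

So the Gram--Schmidt process can be applied to finitely many uniform maps, for large $q$. The orthogonal projection onto the span of their images takes uniform maps to uniform maps.

\subsection{Truncated traces}

Fix a large $T$. Let $\Omega_\gamma$ be the finite set of bundles $E$ of class $\gamma$ such that
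$$\mu(F)\le\mu(E)+T(\rk E-\rk F)$$
for all direct summands $F\ne0$. Let $V_\gamma$ be the space of functions on $\Omega_\gamma$. It contains $\K_\gamma$.

Every bundle is uniquely a sum $E_1\oplus\dots\oplus E_s$ with $E_i\in\Omega_{\gamma_i}$ and $\mu(E_i)-\mu(E_{i+1})>T(\rk E_i+\rk E_{i+1})$. To see this, order the indecomposable summands by decreasing slope, and cut at the vertices of the upper convex hull of the points $(\rk,\mu\rk+T\rk^2)$ of the partial sums. The summands of $E_i$ have slopes within $T(\rk E_i-1)$ of $\mu(E_i)$. So the $E_i$ are separated by gaps, and $V_{\gamma_1}*\dots*V_{\gamma_s}$ is the space of all functions on this \textsl{stratum}.

A decomposition into pieces without gaps refines the one above. So the classes of such pieces decide whether their sum lies in $\Omega_\gamma$, and \eqref{factor} gives
\begin{equation}\label{omega}
\sum_{E\in\Omega_\gamma}w_\rho(E)=J_\rho(\gamma)+\text{(a polynomial in $q^{\pm1}$ and the $J_\rho$ of smaller rank)}.
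\end{equation}

\begin{lemma}\label{span}
Let $2\le r=\rk\gamma\le9$. Then $V_\gamma$ is the orthogonal sum of $\K_\gamma$ and the images of a fixed finite set of uniform maps, whose types have rank less than $r$. The restriction to $\Omega_\gamma$ of a uniform map supported on bundles is uniform, and so is the indicator function of $\Omega_\gamma$.
\end{lemma}

\begin{proof}
We use induction on $r$, for all large $T$. In ranks below $9$ the cusp forms are themselves images of words, so the spaces $V_\beta$ of smaller rank are spanned by finitely many uniform maps. The same then holds for the functions on each stratum with $s\ge2$. Restricting a uniform map to $\Omega_\gamma$ amounts to subtracting its projections to finitely many such strata. So the restriction is uniform.

For the first assertion it now suffices to show that $f\in V_\gamma$ is a cusp form if it is orthogonal to the products $\delta_F*\delta_{F'}$ of non-zero bundles in a suitable bounded family. Consider the function $|\Hom(\cdot,I)|$ on $\Omega_\gamma$, where $\rk I<r$. Deleting the summands of $I$ of very high or very low slope changes it by a constant factor, so we may assume that $I$ is bounded. Sorting maps by kernel and image shows that $|\Hom(\cdot,I)|-1$ is a combination of bounded products. Taking for $I$ one very positive line bundle, we see that the constant function is such a combination too.

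Hence $f$ is orthogonal to $|\Hom(\cdot,I)|$ for every $I$ of rank less than $r$. By induction on the rank and degree of $I$, it is orthogonal to the number of surjections onto $I$, and so to every $\delta_O*\delta_I$. Dually it is orthogonal to every $\delta_I*\delta_O$. By Lemma~\ref{classes}, a product of two or more cusp forms of total rank at most $9$ begins or ends with a line bundle. So $f$ is a cusp form.

Finally, $(f*g,1)=q^*(f,1)(g,1)$. So the pairing of $1$ with a word is uniform for type $\mathbb C$ and zero otherwise. The projection of $1$ to $V_\gamma$ is therefore uniform.
\end{proof}

In particular, on any bounded family of coherent sheaves of one class, the constant function $1$ agrees with a uniform function. Indeed, it agrees with a finite sum of products of some $1_\tau$ and the indicator function of some $\Omega_\beta$.

Let $s$ be a twist by a line bundle, or a power of $\Sigma$. Let $t(\gamma,s)$ be the trace of $s^{-1}H_{s\gamma-\gamma}$ on $\K_\gamma$, taken to be $0$ if $s\gamma-\gamma$ is not the class of a torsion sheaf. Write $\Inj$ for the set of injective maps.

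\begin{proposition}\label{trace}
For $2\le r=\rk\gamma\le9$, each of the numbers
$$\sum_{E\in\Omega_\gamma}\frac{|\Hom(E,sE)|}{|\Aut E|}-t(\gamma,s),\qquad\sum_{E\in\Omega_\gamma}\frac{|\Inj(E,sE)|}{|\Aut E|}-t(\gamma,s),\qquad|\Omega_\gamma|-\dim\K_\gamma$$
is a combination, with uniform coefficients, of the dimensions of the types of rank less than $r$. Moreover, $\dim\K_6$ and $\dim\K_8$ are uniform.
\end{proposition}

\begin{proof}
The two sums and $|\Omega_\gamma|$ are the traces of $s^{-1}\Theta$, $s^{-1}H_{s\gamma-\gamma}$ and the identity, compressed to $V_\gamma$. We compute them in the decomposition of Lemma~\ref{span}. The subspace $\K_\gamma$ gives the subtracted terms. For uniform maps $u,v$ into the spaces $V$, the scalar $v^*H_\tau u$ is uniform by Lemma~\ref{pairing}.

It remains to treat the terms of \eqref{image} with $\rk I<r$. The kernels, images and cokernels which occur are bounded. So we may replace both constant functions by uniform ones, and let $I$ run over finitely many sets $\Omega_\beta$, formed with a larger $T$. Replace the orthonormal basis $|\Aut I|^{1/2}\delta_I$ of $V_\beta$ by one adapted to Lemma~\ref{span}, and apply Lemma~\ref{pairing}.

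For cuspidal $\gamma$ all $m_l\le1$. So the indecomposable summands of $E\in\Omega_\gamma$ have distinct classes and are absolutely indecomposable. Hence $|\Omega_\gamma|$ is a polynomial by Theorem~\ref{kac}. The last assertion follows, first for $r=6$ and then for $r=8$.
\end{proof}

\begin{proposition}\label{nil}
All $J_\rho^{\rm nil}(\gamma)$ are uniform.
\end{proposition}

\begin{proof}
For a nilpotent pair put $G_i=\ker Y^i/\ker Y^{i-1}$. Then $Y$ induces injections $G_{i+1}\to\Sigma^aG_i$. So Lemma~\ref{boundary} applies to the family of pairs for which $G_1$ has no subsheaf of positive slope. We must show that its masses are uniform. For given $\gamma$, only finitely many classes of the $G_i$ occur.

Fix $G_1$, the induced pair $(E/G_1,Y')$, and the injection $\iota:G_2\to\Sigma^aG_1$. To recover $(E,Y)$ we need an extension $E$, and a lift $E/G_1\to\Sigma^aE$ of $Y'$ extending $\iota$. Such data exist, because $\Ext^1(\cdot,\Sigma^aG_1)$ turns the inclusion of $\operatorname{im}Y'$ into a surjection. They form a torsor under the groupoid of extensions of $\operatorname{coker}Y'$ by $\Sigma^aG_1$, so their mass is $q^*$.

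By induction, the mass of pairs with given classes of the $G_i$ is $q^*$ times the mass of chains $G_1\supseteq\Sigma^{-a}G_2\supseteq\cdots$. The latter is a pairing $(\phi,1_{\alpha_1}*\dots*1_{\alpha_s})$, where $\phi$ is the indicator function of finitely many Harder--Narasimhan strata. The $1_{\alpha_i}$ may be replaced by uniform functions.

The indicator function of a stratum is a product of those of semistable bundles. That of the semistable bundles of class $\beta$ is obtained from the indicator function of $\Omega_\beta$ by subtracting the restrictions of finitely many such products with factors of smaller rank. By Lemma~\ref{span} and induction, $\phi$ is uniform of type $\mathbb C$. Lemma~\ref{pairing} finishes the proof.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

Two numbers are still unknown: the traces $t_r(q)$ of $\eta_r$ on $\K_r$, for $r=8,9$. They are real, since $\K_r$ is defined over $\mathbb R$. We obtain them by counting injections $E\to E(\zeta)$ on $\X_r$, where $\zeta=\omega-\eta_r$. For cuspidal $\gamma$, Lemma~\ref{hecke}(ii) gives $t(\gamma,\zeta)=q^{-\langle\gamma,\gamma\rangle}t_r$. Here $2\langle\gamma,\gamma\rangle$ is the sum of the squares of all the multiplicities minus $r^2$. So $t(\gamma,\zeta)$ equals $qt_8$ or $q^2t_9$.

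For $r=8$ we have $\vec z=3\zeta$ and $\vec y=8\zeta$. For $r=9$ we have $\vec z=2\zeta$ and $\vec x=9\zeta$. So the characteristic polynomial of an injection is, respectively,
\begin{gather*}
W^8+p_1zW^5+p_2z^2W^2+p_0y,\\
W^9+p_1zW^7+p_2z^2W^5+p_3z^3W^3+p_4z^4W+p_0x,
\end{gather*}
with $p_i\in\F$ and $p_0\ne0$. It is irreducible, so $E$ has no gap and lies in $\Omega_\gamma$.

This equation eliminates $y$, respectively $x$. So the part of $E$ in degrees $\Z\zeta$ is a graded Cohen--Macaulay module of rank one over $\F[z,W]$. It is therefore free, with automorphism group $\F^\times$, and its basis $1,\dots,W^{r-1}$ shows that it has the cuspidal multiplicities at two of the three points. We recover $E$ from a $W$-invariant flag in the fibre at the third point. This fibre is a cyclic $\F[W]$-module, so flags correspond to factorisations of the characteristic polynomial. Hence, for a suitable cuspidal $\gamma$,
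\begin{equation}\label{D}
\sum_{E\in\Omega_\gamma}\frac{|\Inj(E,E(\zeta))|}{|\Aut E|}=\frac{D_r(q)}{q-1}.
\end{equation}
Here $D_8$ counts the pairs of monic quartics whose product has the form $W^8+p_1W^5+p_2W^2+p_0$ with $p_0\ne0$. Similarly $D_9$ counts the triples of monic cubics whose product has a non-zero constant as its even part.

\subsection{$t_8(q)$}

Let the quartics be $W^4+a_1W^3+\dots+a_4$ and $W^4+b_1W^3+\dots+b_4$, with $a_4b_4\ne0$. The coefficients of $W^7$, $W^6$ and $W$ give $b_1=-a_1$, $a_2+b_2=a_1^2$ and $(a_3,b_3)=s(a_4,-b_4)$ for some $s\in\F$. Those of $W^4$ and $W^3$ give
$$(a_4+b_4)(1-a_1s)+a_2b_2=0,\qquad b_4(a_1-sa_2)=a_4(a_1-sb_2).$$
For $a_1=0$ there are $2(q-1)^2$ solutions. Otherwise scale $W$ so that $a_1=1$. If $sa_2=sb_2=1$, then $a_2=\frac12$ and $s=2$, and there are $q-2$ solutions. If not, then $(a_4,b_4)=g(1-sa_2,1-sb_2)$ with $g(2-s)(1-s)=-a_2b_2$. This gives $2(q-1)$ solutions with $a_2\in\{0,1\}$, another $q-2$ with $a_2=\frac12$, and $(q-3)(q-4)$ others. In total,
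$$D_8(q)=(q-1)(q^2-q+4).$$
By \eqref{D} and Proposition~\ref{trace}, $t_8$ is uniform. So all four types have uniform dimension.

\subsection{$t_9(q)$}

Write the cubics as $(W+a_i)(W^2+b_i)+d_i$. Put $u=W^2$ and $s_i=a_i+d_i/(u+b_i)$. The even part of their product is
$$\big(s_1s_2s_3+u(s_1+s_2+s_3)\big)\prod_i(u+b_i).$$
Let $\{i,j,k\}=\{1,2,3\}$ and $\Pi=a_1a_2a_3$. Expanding at $u=\infty$, we find that the even part is constant if and only if
\begin{gather}
\sum a_i=0,\qquad\sum d_i=-\Pi,\label{ad}\\
\sum d_i(b_i-a_ja_k)=0,\qquad\sum d_ib_i(b_i-a_ja_k)+\sum a_id_jd_k=0.\label{conic}
\end{gather}
If some $d_i=0$, the constant is zero. So $D_9=N-N_0$, where $N$ counts the solutions with $d_1d_2d_3\ne0$, and $N_0$ counts those among them whose product has the form $Wg(W^2)$.

The condition $d_i\ne0$ says that no prime of degree one of $\F[u]$ divides the $i$-th cubic. So $N_0$ is a coefficient of an Euler product over the primes of $\F[u]$. Its factors depend only on the degree of the prime and on how it splits in $\F[W]$. For odd $q$ the number of primes of each kind is a polynomial in $q$. Hence $N_0$ is a polynomial.

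The number of pairs $(a,d)$ satisfying \eqref{ad} with $d_1d_2d_3\ne0$ is also a polynomial. For each of them, \eqref{conic} is an affine plane conic in $b$. If $a=0$, it is a double line. If $\Pi=0$ and $a\ne0$, it meets each line of the plane in direction $(1,1,1)$ exactly once. In both cases it has $q$ points.

Now let $\Pi\ne0$, and let $\psi$ be the quadratic character of $\F$. Completing the square turns the conic into an equation saying that a non-degenerate binary form has the value $\sum a_i^4d_jd_k/(4\sum d_i)$. The form is split or not according as $\epsilon=\psi(-d_1d_2d_3\sum d_i)$ is $1$ or $-1$. So the conic has $q-\epsilon$ points, plus $q\epsilon$ if $\sum a_i^4/d_i=0$.

For fixed $a$, view $d$ as a point of $\mathbb P^2$. The sum of $\epsilon$ over all $d$ is $\psi(-1)$ times the Jacobi sum $J(\psi,\psi,\psi)$, and so equals $q$. On the curve $\sum a_i^4/d_i=0$ put $x_i=a_i^4/d_i$. Then $x_3=-x_1-x_2$, and $\epsilon=\psi(\Phi)$ for
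$$\Phi=a_2^4x_1^2+(a_1^4+a_2^4-a_3^4)x_1x_2+a_1^4x_2^2.$$
The discriminant of $\Phi$ is $8\Pi^2\sum a_i^2$. So the sum of $\psi(\Phi)$ over $\mathbb P^1$ is $q$ if $\sum a_i^2=0$, and is $0$ otherwise. The three excluded points $x_i=0$ each have $\psi(\Phi)=1$.

The non-zero $a$ with $\sum a_i=\sum a_i^2=0$ are the multiples of $(1,\varrho,\varrho^2)$, with $\varrho$ a primitive cube root of unity. There are $(q-1)(1+\chi(q))$ of them. Thus $D_9(q)-q^2(q-1)\chi(q)$ is a polynomial. By \eqref{D} and Proposition~\ref{trace},
\begin{equation}\label{t9}
t_9(q)-\chi(q)\quad\text{is uniform}.
\end{equation}

\subsection{$J_\rho(\gamma)$}

We return to $\X=\X_{45}$ and $0<\rho\le5$. By Lemma~\ref{hecke}, Proposition~\ref{trace} and \eqref{omega}, $J_\rho(\gamma)$ is uniform in ranks below $9$. In rank $9$, $J_\rho(\gamma)-t(\gamma,\Sigma^a)$ is uniform. So let $\gamma$ be full and cuspidal, and put $\theta=\{l\in\Z/45\mid m_l=1\}$. This is a transversal for $\Z/45\to\Z/9$.

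If $b>1$, then $\gamma$ and $\Sigma^a\gamma$ live on different copies of $\X$, and $t(\gamma,\Sigma^a)=0$. If $b=1$, then by \eqref{fe} a non-zero trace requires injections from class $\gamma$ to $\gamma(a\lambda)$, and from $\gamma(a\lambda)$ to $\gamma(\omega)$. Their determinants are non-zero forms in $x,y,z^9$ of weights $9a$ and $39-9a$. There are no forms of weight $9$, $3$ or $-6$. So only $\rho=2$ and $\rho=3$ remain.

These two cases agree. The sets $\theta$ and $\theta+18$ are disjoint, so every map $E\to E(2\lambda)$ factors through $E(2\lambda-\vec z)$. By Serre duality, $w_3(E)=q^*w_2(E)$ for all $E$ of class $\gamma$. Hence $J_3(\gamma)-q^*J_2(\gamma)$ is uniform.

Since $2\lambda=18\vec z-\vec y$, we have
$$\gamma(2\lambda)-\gamma=\sum_l(n_l-3)S_l,\qquad n_l=|\theta\cap[l-18,l-1]|.$$
This is a subsum of $\tau_0$ if and only if $n_l=3$ for all $l\in\theta$; the other $n_l$ then lie in $\{3,4\}$. Call such $\theta$ and $\gamma$ \textsl{admissible}. By Lemma~\ref{hecke} the trace is zero for the other classes. For admissible $\gamma$, the operator in question, or its inverse, is the twist on $\X_9$ by an element $j\vec z-\vec y$ of degree zero. That element is $\eta_9$, so $t(\gamma,\Sigma^2)=t_9$.

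It remains to count the admissible classes. Write $\theta$ as an increasing sequence with $\theta_{i+9}=\theta_i+45$. The condition reads
$$\theta_{i+3}-\theta_i<18<\theta_{i+4}-\theta_i.$$
Put $\phi_j=\theta_{4j}-18j$. Then $\phi_{j+9}=\phi_j+18$, and the condition becomes $\phi_j<\phi_{j+1}$ and $\phi_{j+3}<\phi_j+9$. This is a bijection between sequences which commutes with translations. So the number of admissible $\theta$ is $45/18$ times the number of transversals $\phi$ for $\Z/18\to\Z/9$ such that
$$h(l):=|\phi\cap[l,l+8]|\ge4\quad\text{for all }l\in\phi.$$
The function $h$ falls by one after each $l\in\phi$ and rises by one otherwise, and $h(l+9)=9-h(l)$. So these transversals correspond to the walks of nine steps $\pm1$ in $\{3,4,5,6\}$ from some $h$ to $9-h$. There are $21+55+55+21=152$ such walks, and hence $380$ admissible sets $\theta$.

For each of them there are two choices of multiplicities at $x=0$, and nine degrees modulo the twist by $\vec c=30\lambda$. So the number of admissible classes modulo $\lambda$ is $380\cdot2\cdot9/30=228$.

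\bigskip
We can now conclude. For $\rho=2,3$ there are $228\ell$ admissible classes with slope in $(0,\ell]$. By \eqref{t9}, each contributes $q^*\chi(q)$ to the coefficient of $\prod e_l$ in $\log Z_\rho$, and every other contribution is a uniform quantity times $q^*$. Combining Lemma~\ref{five} with Propositions~\ref{first}, \ref{mass}, \ref{circle} and \ref{nil}, we obtain
$$\frac{A_{45}(q)-G(q)}{q-1}\equiv U(q)+2\cdot228\,\chi(q)\pmod5$$
for all $q$ close enough to $1$ in $\Z_5$. Here $U$ is a fixed finite sum of rational functions of $q$, multiplied by powers of $q$ with exponents in $\Z_5$. So $U$ is $5$-adically meromorphic at $q=1$. The congruence shows that it is bounded along a sequence tending to $1$. It therefore has no pole there, and is constant modulo $5$ near $1$. Since $456\equiv1\pmod5$, Theorem~\ref{main} follows.\hfill$\Box$

\end{document}
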